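\documentclass{amsart}
\usepackage{amsmath,amssymb,array}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Cr}{\operatorname{Cr}_2(\mathbb C)}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}

\title{The conjugacy classes of finite de Jonqui\`eres subgroups in the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify up to conjugacy all finite subgroups of the complex plane Cremona group, solvable or not, that preserve a pencil of rational curves. The invariant is a Galois cover of the line. The embeddings are parametrized by explicit rational varieties. We determine when two points of these varieties give conjugate embeddings; this requires a conic bundle with at most four singular fibres. Together with known results on del Pezzo surfaces, this completes the conjugacy classification of finite subgroups. For nonsolvable groups we obtain a list, with equations, in which every class occurs exactly once.
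\end{abstract}

\maketitle

\section{Introduction.}

The study of finite subgroups of the plane Cremona group $\Cr$ goes back to Bertini, Kantor and Wiman. Manin and Iskovskikh turned it into the birational classification of rational surfaces with a group action. In this way Bayle and Beauville \cite{BB} classified involutions, Blanc \cite{Bl2} classified cyclic groups, and Dolgachev and Iskovskikh \cite{DI} described the minimal models of arbitrary finite groups.

\begin{definition}
Let $G$ be a finite group acting faithfully on a smooth projective rational surface $S$. We write $S\in\mathbb D$ if $S$ is a del Pezzo surface and $\Pic(S)^G\simeq\ZZ$. We write $S\in\mathbb{CB}$ if $S$ is equipped with an equivariant conic bundle structure $S\to\PP^1$ and $\Pic(S)^G\simeq\ZZ^2$. In the second case $r=8-K_S^2$ is the number of singular fibres.
\end{definition}

Every embedding $G\to\Cr$ comes from a surface in $\mathbb D\cup\mathbb{CB}$. Two embeddings are conjugate if and only if the surfaces are equivariantly birational. The conjugacy classes of \emph{subgroups} isomorphic to $G$ are the $\Aut(G)$-orbits of conjugacy classes of embeddings, so we work mostly with embeddings.

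\begin{definition}
The \emph{de Jonqui\`eres group} $J=PGL_2(\CC(t))\rtimes PGL_2(\CC)$ is the group of birational maps of $\PP^1\times\PP^1$ compatible with the projection $(x,t)\mapsto t$. A \emph{$J$-class} is an embedding $G\to J$ up to conjugation in $J$.
\end{definition}

An invariant pencil of rational curves on a rational $G$-surface defines a $J$-class, and every $J$-class has a model in $\mathbb{CB}$. Two problems were left open in \cite[Section 9]{DI}:
\begin{itemize}
\item to classify the finite subgroups of $J$ up to conjugacy in $\Cr$;
\item to describe the varieties which parametrize the conjugacy classes.
\end{itemize}
Tsygankov \cite{Ts} studied them for nonsolvable groups. He gave equations of the minimal conic bundles, but did not determine in general which of them are related by elementary transformations. Since then, the embeddings of simple groups were classified in \cite{Ch}, and the linearizable groups in \cite{PSY}. Cheltsov, Tschinkel and Zhang \cite{CTZ1,CTZ2} completed the birational classification for the class $\mathbb D$, leaving aside nonlinear actions on conic bundles. For conic bundles, Esna Ashari \cite{EA} recently settled the case of elementary abelian groups.

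In this paper we solve both problems for all finite subgroups of $J$.
\begin{enumerate}
\item A $J$-class is determined by the action on a general fibre and by a curve with an action of an explicit finite group. All such data occur (Theorem \ref{thJ}).
\item The $J$-classes form a countable union of explicit \emph{rational} varieties (Theorem \ref{thM}).
\item For $r\ge5$, conjugacy in $\Cr$ is the same as conjugacy in $J$. For $r=4$, all exceptions come from one family of quartic surfaces and from $2$-groups of order at most $32$. For $r\le3$ each group has finitely many $J$-classes, and conjugacy among them is generated by one explicit move (Theorem \ref{thC}).
\item The nonsolvable subgroups of $\Cr$ are listed without repetitions (Theorem \ref{thL}). This sharpens the main result of \cite{Ts} and corrects some of its entries.
\end{enumerate}

The use of Galois cohomology of centralizers follows Beauville's treatment of finite subgroups of $PGL_2$ over a field \cite{Be}. Cohomological arguments for cyclic and elementary abelian subgroups of $J$ appear in \cite{Bl2,EA}. The case $r\le3$ of (3) overlaps with \cite{CTZ1,CTZ2}.

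Section \ref{sD} collects known facts on del Pezzo surfaces and links. Section \ref{sCB} proves (1) and (2), Section \ref{sC} proves (3), and Section \ref{sL} proves (4).

We work over $\CC$ and use the following notation.
\begin{itemize}
\item $\Gamma=PGL_2(\CC)$, and $\varepsilon_n$ is a primitive $n$-th root of unity.
\item $\ZZ_n$ is cyclic of order $n$, and $D_n$ is dihedral of order $2n$.
\item $\bar A_5\subset SL_2(\CC)$ is the preimage of a fixed subgroup $A_5\subset\Gamma$.
\item $P\circ\bar A_5=(P\times\bar A_5)/\langle(z,-1)\rangle$, where $z$ is a central involution of $P$.
\item An equivariant map commutes with every element of the group.
\end{itemize}

\section{Case of del Pezzo surfaces.}\label{sD}

Nothing in this section is new. We need the following part of the classification of links. The assertion on quadrics with $d=4$ is due to Yasinsky; see \cite[Lemma 2.1]{CTZ2}.

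\begin{theorem}[{\cite{Is1}, \cite[Section 7]{DI}}]\label{links}
An equivariant birational map between surfaces in $\mathbb D\cup\mathbb{CB}$ is a composition of isomorphisms and links of the following kinds.
\begin{itemize}
\item[(a)] An elementary transformation of a conic bundle at an orbit whose points lie on distinct smooth fibres. These links suffice to factor maps compatible with the conic bundle structures.
\item[(b)] The exchange of two conic bundle structures on a del Pezzo surface of degree $8$, $4$, $2$ or $1$.
\item[(c)] The blow-up $S\to X$ of an orbit of length $d$, or its inverse, where $X\in\mathbb D$, $S\in\mathbb{CB}$, and $(K_X^2,d,r)$ is $(9,1,0)$, $(8,2,2)$, $(9,4,3)$ or $(4,1,5)$.
\item[(d)] A link $X\dashrightarrow X'$ within $\mathbb D$, centred at an orbit of length $d<K_X^2$.
\end{itemize}
In case {\rm(d)}, the surfaces $X$ and $X'$ are equivariantly isomorphic if $K_X^2\le4$, or if $X$ is a quadric and $d=4,6,7$. The other links of this kind from a quadric have $d=1,3,5$ and $K_{X'}^2=9,6,5$ respectively. For $d=3$ the group fixes a point of $X'$ outside the $(-1)$-curves. A link from $\PP^2$ with $d=6$ leads to $\PP^2$.
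\end{theorem}

\begin{theorem}[{cf. \cite{DI,Ts,Ch,CTZ2}}]\label{eleven}
Up to conjugacy, exactly eleven finite nonsolvable subgroups of $\Cr$ are not conjugate into $J$:
\begin{itemize}
\item $A_5$, $L_2(7)$, $A_6$, acting primitively on $\PP^2$;
\item $A_5\wr\ZZ_2$, $A_5\times\ZZ_2$, $S_5$, acting on $\PP^1\times\PP^1$ and exchanging the rulings;
\item $A_5$, $S_5$ on the quintic del Pezzo surface, and $S_5$ on the Clebsch cubic;
\item $L_2(7)$, $\ZZ_2\times L_2(7)$ on the double plane branched along the Klein quartic.
\end{itemize}
\end{theorem}

\begin{proof}
Apart from quadrics and planes with a fixed point, these are the nonsolvable actions of class $\mathbb D$ in \cite[Sections 4 and 6]{DI}. On a quadric, $G\cap(\Gamma\times\Gamma)$ is conjugate to $A_5\times A_5$, to the diagonal, or to the graph of an outer involution of $A_5$. Each of these is self-normalizing in $\Gamma\times\Gamma$ and is normalized by the exchange of factors. This gives the three groups.

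The stabilizer of a point embeds in $GL_2(\CC)$. Hence, on the listed surfaces of degree at least $5$, an orbit of length less than $K_X^2$ exists only for $A_5$ on $\PP^2$, and it has length $6$. By Theorem \ref{links}, no link leads from an entry of the list to another entry or to a conic bundle.
\end{proof}

\section{Case of conic bundles.}\label{sCB}

\subsection{Conjugacy in the de Jonqui\`eres group.}
Let $\rho:G\to J$ be an embedding, and write
$$\rho(g)(x,t)=(a_g(t)x,\ \beta(g)t).$$
Put $F=\ker\beta$ and $B=G/F$. Choose a dense open $B$-invariant set $U\subset\PP^1$ on which $B$ acts freely and all $a_g:U\to\Gamma$ are regular. For $t\in U$ we get a homomorphism $\alpha_t:F\to\Gamma$, $f\mapsto a_f(t)$. Homomorphisms from a finite group to $\Gamma$ are rigid up to conjugation. So all $\alpha_t$ are conjugate to one embedding $\alpha$. Moreover,
\begin{equation}\label{conj}
\alpha_{\beta(g)t}(gfg^{-1})=a_g(t)\,\alpha_t(f)\,a_g(t)^{-1}.
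\end{equation}
Thus $(F,\alpha)$ is a fibre type in the following sense.

\begin{definition}
A \emph{fibre type} of $G$ is a normal subgroup $F$ with an embedding $\alpha:F\to\Gamma$ such that the group
$$\widetilde E=\{(g,n)\in G\times\Gamma:\ \alpha(gfg^{-1})=n\alpha(f)n^{-1}\text{ for all }f\in F\}$$
maps onto $G$. We fix one $\alpha$ in each $\Gamma$-conjugacy class.
\end{definition}

Let $Z$ be the centralizer of $\alpha(F)$ in $\Gamma$, let $Z^\circ$ be its identity component, and put $\Pi=Z/Z^\circ$. Klein's classification gives:
\begin{equation}\label{table}
\begin{array}{c|cccccc}
F&1&\ZZ_2&\ZZ_n\ (n\ge3)&\ZZ_2^2&D_n\ (n\ge3)&A_4,S_4,A_5\\ \hline
Z&\Gamma&\CC^*\rtimes\ZZ_2&\CC^*&\ZZ_2^2&\ZZ_2&1\\
\Pi&1&\ZZ_2&1&\ZZ_2^2&\ZZ_2&1
\end{array}
\end{equation}
The graph of $\alpha$ is normal in $\widetilde E$. Let $E$ be the quotient, and put $H=E/Z^\circ$, where $Z$ is embedded by $z\mapsto(1,z)$. We have exact sequences
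$$1\to Z\to E\to B\to1,\qquad 1\to\Pi\to H\to B\to1.$$
The finite group $H$ depends only on $G$ and the fibre type.

\begin{definition}
An \emph{$H$-curve} is a smooth projective curve $C$, possibly disconnected, with an action of $H$ which is free on a dense open set, such that $C/\Pi\simeq\PP^1$.
\end{definition}

We attach an $H$-curve to $\rho$. Consider the variety of frames
$$\mathcal T_\rho=\{(h,t)\in\Gamma\times U:\ \alpha_t=h\alpha h^{-1}\}.$$
It is a $Z$-torsor over $U$, being a pull-back of $\Gamma\to\Gamma/Z$. By \eqref{conj}, the group $\widetilde E$ acts on it by
$$(g,n)(h,t)=(a_g(t)hn^{-1},\ \beta(g)t).$$
The graph of $\alpha$ acts trivially, so $\mathcal T_\rho$ is an $E$-torsor over $U/B$. Let $C_\rho$ be the smooth completion of $\mathcal T_\rho/Z^\circ$. It is an $H$-curve.

\begin{theorem}\label{thJ}
For every finite group $G$, the map $\rho\mapsto(F,\alpha,C_\rho)$ is a bijection from the set of $J$-classes onto the set of triples consisting of a fibre type $(F,\alpha)$ and an $H$-curve up to $H$-equivariant isomorphism.
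\end{theorem}

\begin{proof}
A conjugating element of $J$ carries frames to frames, so the map is well defined. Fix a fibre type and a faithful action of $B$ on $\PP^1$. Put $K=\CC(t)$ and $k=K^B$.

First we recover the embedding from the torsor. Let $\mathcal T$ be an $E$-torsor over $k$, with a $B$-equivariant identification $\mathcal T/Z=\operatorname{Spec}K$. The group $\widetilde E$ acts on $\PP^1\times\mathcal T$ by $(g,n)(x,\tau)=(nx,(g,n)\tau)$. Hence $G=\widetilde E/Z$ acts on the conic $(\PP^1\times\mathcal T)/Z$ over $K$. This conic is $\PP^1_K$ by Tsen's theorem. Using the lifts $(f,\alpha(f))$, we see that $F$ acts on the geometric fibre through $\alpha$. So we obtain an embedding $G\to J$ of the given fibre type. Its torsor of frames is $\mathcal T$, where $\tau$ corresponds to the frame $x\mapsto[x,\tau]$. If $\mathcal T$ comes from $\mathcal T_\rho$, then $[x,(h,t)]\mapsto(hx,t)$ identifies the new action with $\rho$.

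Now $k$ is a perfect field of cohomological dimension one. By the theorems of Steinberg and Springer \cite[III.2.3--2.4]{Se}, every torsor under a connected linear $k$-group is trivial, and the map
$$H^1(k,E)\to H^1(k,E/E^\circ)=H^1(k,H)$$
is bijective. An $H$-curve defines a faithful action of $B$ on $C/\Pi=\PP^1$ and an $H$-torsor over $k$. This torsor lifts to an $E$-torsor, which proves surjectivity.

Suppose that $\rho$ and $\rho'$ have the same fibre type and $C_\rho\simeq C_{\rho'}$. After conjugating by an automorphism of the base, we may assume that the isomorphism lies over the identity of $\PP^1$. Its lifts to isomorphisms of $E$-torsors $\mathcal T_\rho\to\mathcal T_{\rho'}$ form a torsor under a $k$-form of $Z^\circ$. So there is a lift over $k$. By the first part of the proof, $\rho$ and $\rho'$ are conjugate in $J$.
\end{proof}

\begin{remark}\label{fixed}
Evaluating a frame at a fixed point of an involution in $\alpha(F)$ describes $C_\rho$ in terms of fixed curves. Here we take only the components which dominate the base.
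\begin{itemize}
\item If $\Pi=1$, then $H=B$ and $C_\rho$ is the base.
\item If $F=\ZZ_2$, then $\alpha(F)\subset Z^\circ$, so $H=B\times\ZZ_2$ for every central extension $G$. The curve $C_\rho$ is the fixed curve of $F$, with its $B$-action and its involution over the base.
\item If $F=D_n$ with $n\ge3$, then $C_\rho$ is the fixed curve of a noncentral involution of $F$.
\item If $F=\ZZ_2^2$, then $\Pi=\alpha(F)$, and $C_\rho/\langle\alpha(f)\rangle$ is the fixed curve of $f\ne1$.
\end{itemize}
\end{remark}

\subsection{The singular fibres.}
The number $r$ can be read off from the triple.

\begin{lemma}\label{sing}
Let $S\in\mathbb{CB}$ represent $\rho$. Let $t\in\PP^1$, let $e$ be the order of its stabilizer in $B$, and let $g\in G$ map to a generator of this stabilizer. The fibre over $t$ is singular if and only if one of the following holds:
\begin{enumerate}
\item $C_\rho\to\PP^1$ is ramified over $t$;
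\item $F\ne1$ is cyclic, its fixed curve has two branches over $t$, the element $g$ interchanges them, and $g^e\ne1$.
\end{enumerate}
In particular, $r$ depends only on the $J$-class, and $r=0$ if $F=1$.
\end{lemma}

\begin{proof}
Let $G_t=\langle F,g\rangle$. For $h\in G_t$ let $\delta(h)\in\ZZ/2$ be the order at $t$ of the determinant of a matrix representing $a_h$. Then $\delta$ is a homomorphism. It does not change under meromorphic changes of the fibre coordinate near $t$.

If the fibre is smooth, then $\delta=0$, and the torsor of frames extends over $t$, so $C_\rho$ is unramified there. If the fibre is singular, some $h\in G_t$ interchanges its components. After one component is contracted, $h$ becomes an elementary transformation, so $\delta(h)=1$. It remains to compute $\delta$ when $C_\rho$ is unramified over $t$.

If $F=1$, we may take all $a_h=1$ by Theorem \ref{thJ}. If $F$ is not cyclic, then $Z$ is finite and there is a meromorphic frame near $t$. In this frame all $a_h$ lie in the finite normalizer of $\alpha(F)$, so $\delta=0$.

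Let $F\ne1$ be cyclic. Choose local coordinates $(x,s)$ in which the fixed branches are $x=0,\infty$ and
$$g(x,s)=(c(s)x^{\pm1},\ \varepsilon_es).$$
Then $\delta(F)=0$ and $\delta(g)\equiv v$, where $v$ is the order of $c$ at $0$. For the sign $+$, the condition $g^e\in F$ gives $v=0$. For the sign $-$, the number $e$ is even and $g^2$ multiplies $x$ by $c(\varepsilon_es)/c(s)$. Hence $g^e\in F$ is multiplication by $\varepsilon_e^{ve/2}=(-1)^v$.
\end{proof}

\subsection{The parameter varieties.}
Fix a fibre type and a faithful action of $B$ on $\PP^1$, the latter up to conjugacy. For a given $G$ there are finitely many choices. Let $Z_B$ be the centralizer of $B$ in $\Gamma$. Let $\Lambda\subset\PP^1/B$ be the branch set of $\PP^1\to\PP^1/B$; it has $0$, $2$ or $3$ points. The group $B$ acts on $\Pi$ by conjugation. Put
$$Y=\big(\PP^1\times(\Pi\setminus\{1\})\big)/B=Y_1\sqcup\dots\sqcup Y_c .$$
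Here $c\le3$ and each $Y_i\simeq\PP^1$. For $\mathbf m=(m_1,\dots,m_c)\in\ZZ_{\ge0}^c$ put $m=\sum m_i$, and let
$$U_{\mathbf m}\subset\prod\Sym^{m_i}Y_i=\prod\PP^{m_i}$$
be the open set of configurations whose $m$ points have distinct images in $(\PP^1/B)\setminus\Lambda$.

For $B\ne1$ put $\nu=|\Pi^B|\cdot|\Pi|^{|\Lambda|-2}$. For $B=1$ the components $Y_i$ correspond to the elements $z_i\ne1$ of $\Pi$. In this case put $\nu=1$ if $\prod z_i^{m_i}=1$, and $\nu=0$ otherwise.

\begin{theorem}\label{thM}
The $J$-classes with the given fibre type and action on the base correspond bijectively to the points of
$$\coprod_{\mathbf m}\big(U_{\mathbf m}\times\{1,\dots,\nu\}\big)/Z_B,$$
where $Z_B$ acts naturally on $U_{\mathbf m}$ and permutes the $\nu$ copies. Every connected component is an irreducible rational affine variety of dimension $\max(0,m-\dim Z_B)$. Its points have $r\ge m|B|$.
\end{theorem}

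\begin{proof}
By Theorem \ref{thJ}, we must classify $H$-curves up to isomorphism over $\PP^1$ and then divide by $Z_B$. Such a cover has an inertia element $z_t\in\Pi$ at each $t\in\PP^1$. The pairs $(t,z_t)$ with $z_t\ne1$ and $t$ not over $\Lambda$ define a point of some $U_{\mathbf m}$. Lemma \ref{sing} gives $r\ge m|B|$.

We count the covers over a given point of $U_{\mathbf m}$. They are the lifts to $H$ of the monodromy of $\PP^1\to\PP^1/B$, up to conjugation by $\Pi$, with prescribed values on loops around the $m$ new branch points. For $B=1$ the only condition is the product relation. For $B\ne1$ the fundamental group is free on these loops and $|\Lambda|-1$ further loops. So there are $|\Pi|^{|\Lambda|-1}$ lifts, and $\Pi$ acts on them with stabilizer $\Pi^B$. In both cases there are $\nu$ covers.

Next we label them. Fix a cover $C_0$ with $m=0$. Twisting $C_0$ identifies the set of all covers with $H^1(k,\Pi)$, where $k=\CC(\PP^1/B)$. If $|\Pi|=2$, Kummer theory identifies this group with the group of finite subsets $\Sigma\subset Y$ of even cardinality. If $|\Pi|=4$, then $\Pi$ is the sum-zero direct summand of the permutation module $\mathbb F_2[\Pi\setminus\{1\}]$. By Shapiro's lemma and Kummer theory, $H^1(k,\Pi)$ is then the kernel of the norm
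$$\CC(Y)^*/\CC(Y)^{*2}\to k^*/k^{*2}.$$
This is the group of finite subsets $\Sigma\subset Y$ which have an even number of points on each $Y_i$ and in each fibre of $Y\to\PP^1/B$.

The part of $\Sigma$ not over $\Lambda$ is equivalent to the point of $U_{\mathbf m}$. It is the configuration itself if $|\Pi|=2$. If $|\Pi|=4$, each point of the configuration is replaced by the other two points of its fibre. The part of $\Sigma$ over $\Lambda$ is subject to parity conditions which depend only on $\mathbf m$. We use this part as the label. An element $\gamma\in Z_B$ acts by $\Sigma\mapsto\gamma\Sigma+\Sigma_\gamma$, where $\Sigma_\gamma$ corresponds to $\gamma C_0$ and so lies over $\Lambda$. This proves the first assertion.

Each component is $U_{\mathbf m}/Z'$, where $Z_B^\circ\subset Z'\subset Z_B$. If $m<\dim Z_B$, it is a point. Otherwise $U_{\mathbf m}$ is affine, and the reductive group $Z'$ acts with finite stabilizers. So the orbit space is an affine variety of the stated dimension.

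It remains to prove rationality. For $B=1$ the component is birational to the quotient of a linear representation of $SL_2\times(\CC^*)^c$. All such quotients are rational by the theorem of Katsylo and Bogomolov (see \cite[Theorem 2.2]{Ma}).

Let $B\ne1$. By \eqref{table}, $Z'$ has a subgroup $Z''$ of index at most $2$ which is $1$, $\ZZ_2$ or $\CC^*$. Choose a coordinate on each $Y_i$ so that $Z''$ fixes $0$ and $\infty$, and $Z'$ preserves $\{0,\infty\}$. Then $Z''$ acts by translations on the open torus of $\prod\PP^{m_i}$. The group $Z'/Z''$ acts on the quotient torus by monomial maps with coefficients. Every integral representation of $\ZZ_2$ is a sum of trivial, sign and regular representations. So in suitable coordinates the generator acts as a product of maps
$$x\mapsto\pm x,\qquad x\mapsto a/x,\qquad (x,y)\mapsto(ay,x/a).$$
Each of these is birationally linear. Hence the quotient is rational.
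\end{proof}

In particular, a given group $G$ has only finitely many $J$-classes with $r\le3$.

\section{Conjugacy in the Cremona group.}\label{sC}

For $\lambda\ne0,\pm1$ let $X_\lambda$ be the double cover of $\PP^1\times\PP^1$ given by
\begin{equation}\label{Xl}
w^2=u^2v^2+\lambda(u^2+v^2)+1.
\end{equation}
It is a quartic del Pezzo surface with two conic bundles, $u$ and $v$.

Call two $J$-classes \emph{adjacent} if they are defined by two invariant pencils of lines or conics on one $G$-surface, which is a plane or a smooth quadric.

\begin{theorem}\label{thC}
Two distinct $J$-classes of embeddings of $G$, with $r$ and $r'$ singular fibres, are conjugate in $\Cr$ if and only if one of the following holds.
\begin{enumerate}
\item $r=r'=4$, and the classes are defined by $u$ and $v$ on some $X_\lambda$, where $G$ preserves both conic bundles and contains the involution $w\mapsto-w$.
\item $r,r'\le3$, and the classes are joined by a chain of adjacent classes.
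\end{enumerate}
Thus for $r\ge5$ the triple $(F,\alpha,C_\rho)$ is a complete invariant of conjugacy in $\Cr$. In case {\rm(1)}, $G$ is a $2$-group of order at most $32$, and the conjugacy class contains at most two $J$-classes, or at most three if $G\simeq\ZZ_4$.
\end{theorem}

For $G=\ZZ_2^2$, case (1) was discovered by Blanc \cite[Lemma 8.1.12]{Bl1}; see also \cite{EA}.

\begin{proof}
The conditions are clearly sufficient. For the converse, factor a conjugating map by Theorem \ref{links}. The list of links shows that either $r=r'\ge4$ or $r,r'\le3$. Links of kind (a) do not change the $J$-class.

If $r\ge6$, the only other links are of kind (b), in degree $2$ or $1$. The Geiser or Bertini involution commutes with $G$ and acts as $-1$ on $K_S^\perp$. So it interchanges the two conic bundles, and they define the same $J$-class (compare \cite{BM} for real surfaces). The remaining cases are Lemmas \ref{r5}--\ref{r3} below.
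\end{proof}

\subsection{Case $r=5$.}
Here a chain of links can leave $\mathbb{CB}$ only for a quartic surface $X\in\mathbb D$. Links of kind (d) do not change $X$. So the following lemma suffices. Birational maps between such quartic surfaces are studied in \cite{ST}.

\begin{lemma}\label{r5}
Let $X\in\mathbb D$ have degree $4$, and let $p,p'$ be fixed points of $G$ defining links of kind {\rm(c)}. Then the two resulting conic bundles have the same $J$-class.
\end{lemma}

\begin{proof}
Write $X=\{\sum x_i^2=\sum\lambda_ix_i^2=0\}\subset\PP^4$, and let $\sigma_i$ change the sign of $x_i$. The group $\Aut(X)$ permutes the $\sigma_i$. They generate the kernel of its action on the pencil of quadrics.

The conic bundle attached to $p$ is given by the hyperplanes containing the tangent plane at $p$. These are the tangent hyperplanes at $p$ to the quadrics of the pencil. So both conic bundles have $F=G\cap\langle\sigma_0,\dots,\sigma_4\rangle$, and $F\ne1$ by Lemma \ref{sing}. A point of $X$ has at most two zero coordinates, and the corresponding $\sigma_i$ generate its stabilizer in $\langle\sigma_0,\dots,\sigma_4\rangle$. After renumbering, there are two cases.

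Suppose that $\sigma_0\sigma_1\in F\subset\langle\sigma_0,\sigma_1\rangle$. Then $p$ and $p'$ lie in the set $\{x_0=x_1=0\}$, which consists of the four points $p,\sigma_2p,\sigma_3p,\sigma_4p$. Say $p'=\sigma_2p$. The group $G$ permutes $\sigma_2,\sigma_3,\sigma_4$ and fixes $p$ and $p'$. So it commutes with $\sigma_2$, which identifies the two conic bundles.

Suppose that $F=\langle\sigma_0\rangle$. Its fixed curve is the genus one curve $C=\{x_0=0\}$, which contains $p$ and $p'$. The conic bundles cut out the pencils $|\mathcal O_C(1)-2p|$ and $|\mathcal O_C(1)-2p'|$. Translation by the invariant class $p-p'$ commutes with $G$ and carries the first pencil to the second. So the two $H$-curves are isomorphic, and Theorem \ref{thJ} applies.
\end{proof}

\subsection{Case $r=4$.}
Here only links of kinds (a) and (b) occur. Let $X$ be a quartic del Pezzo surface with two structures $\pi_1,\pi_2$ of class $\mathbb{CB}$. Let $F_1,F_2$ be the kernels of the actions on their bases; both are nontrivial. The map $(\pi_1,\pi_2)$ is a double cover of $\PP^1\times\PP^1$, branched along a smooth curve $C$ of bidegree $(2,2)$. Let $\sigma$ be the covering involution.

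The image $\bar G\subset\Gamma\times\Gamma$ of $G$ acts faithfully on $C$. It commutes with the involutions $\iota_1\ne\iota_2$ of $C$ over the two factors. The \emph{linear part} of an automorphism of $C$ is its action on $\Pic^0(C)$. A \emph{reflection} is an automorphism with linear part $-1$. The product $\iota_2\iota_1$ is the translation by some $\eta\ne0$, which is fixed by the linear parts of $\bar G$.

\begin{lemma}\label{r4a}
If $\pi_1,\pi_2$ define distinct $J$-classes, then $\bar G$ contains a reflection, $(X,\pi_1,\pi_2)\simeq(X_\lambda,u,v)$ for some $\lambda$, and $G$ is a $2$-group of order at most $32$ containing $\sigma$.
\end{lemma}

\begin{proof}
The image of $F_i$ in $\bar G$ lies in $\langle\iota_i\rangle$. Suppose that $\bar G$ contains no reflection. Then $F_1=F_2=\langle\sigma\rangle$, and the linear parts form a group of order $1$ or $3$. In the latter case $3\eta=0$. In both cases $\eta=2a$ for some class $a$ fixed by the linear parts. Translation by $a$ commutes with $\bar G$ and conjugates $\iota_1$ to $\iota_2$. By Theorem \ref{thJ} the $J$-classes coincide, a contradiction.

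So $\bar G$ contains a reflection. Hence $2\eta=0$, and $\iota_1,\iota_2$ commute. Choose coordinates on the factors so that $\iota_1=(u,-v)$ and $\iota_2=(-u,v)$. The equation of $C$ is then even in $u$ and in $v$. Since $C$ is smooth, rescaling gives \eqref{Xl}. The translations in $\bar G$ commute with $\iota_1$, so they are $2$-torsion. The linear parts fix $\eta$, so their orders divide $4$. Thus $|\bar G|$ divides $16$.

Suppose that $\sigma\notin G$. Then $F_1$ is generated by one of the maps $(u,-v,\pm w)$, and it is central. Its fixed curve lies over exactly one of the lines $v=0$, $v=\infty$. So $G$ preserves each of these lines, and likewise the lines $u=0$, $u=\infty$. A map $(au,bv)$ preserves $C$ only if $a^2=b^2=1$. Hence $G=F_1\times F_2$, and the stabilizer of each singular fibre of $\pi_1$ is $F_1$. But $(u,-v,w)$ preserves the components of the fibres $u^2=-\lambda$, and $(u,-v,-w)$ preserves those of the fibres $\lambda u^2=-1$. This contradicts $\Pic(X)^G\simeq\ZZ^2$.
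\end{proof}

Call two distinct $J$-classes \emph{linked} if they arise from such a surface $X$. The next lemma shows that one link always suffices, and gives the bounds in Theorem \ref{thC}.

\begin{lemma}\label{r4b}
Suppose that a class $c$ is linked to two distinct classes $c'$ and $c''$. Then $G\simeq\ZZ_4$, the classes $c'$ and $c''$ are linked, and $c$ is linked to no other class.
\end{lemma}

\begin{proof}
We first record some facts about \eqref{Xl}. The reflections commuting with $\iota_1$ form the set
$$R=\{\iota_1,\ \iota_2,\ (-1/u,1/v),\ (1/u,-1/v)\}.$$
They generate a group $W\simeq\ZZ_2^3$, which consists of all automorphisms of $C$ that commute with $\iota_1$ and have linear part $\pm1$. The preimage of $W$ in $\Aut(X_\lambda)$ is generated by the sign changes and $(1/u,1/v,w/(uv))$. So $\iota_1,\iota_2$ lift to involutions, while the other two elements of $R$ lift to elements of order $4$. The commutator pairing $W\times W\to\langle\sigma\rangle$ has radical $\langle\iota_1\iota_2\rangle$.

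Let $X'$ and $X''$ link $c$ to $c'$ and $c''$, with $\pi_1$ defining $c$ on both. Suppose that $\iota_1\in\bar G$. Then $F_1\simeq\ZZ_2^2$ has no fixed point on a smooth fibre, so there are no elementary transformations. Hence $X'\simeq X''$ as $G$-conic bundles, and $c'=c''$, a contradiction.

Therefore $\iota_1\notin\bar G$ and $F_1=\langle\sigma\rangle$. By Remark \ref{fixed} we may identify the branch curves of $X'$ and $X''$, together with $\iota_1$ and the action of $G$. Let $\iota_2',\iota_2''\in R$ be the second involutions.

Suppose that $\iota_2'\in\bar G$. It lifts to an involution of $G$, so $\iota_2''=\iota_2'$. Then $X'$ and $X''$ are the same surface $X_\lambda$, and the two actions differ by a character $\chi:\bar G\to\langle\sigma\rangle$. Note that $\iota_1\iota_2'\notin\bar G$. If $\bar G\subset W$, it follows that $\chi$ is the commutator with an element of $W$.

If $\bar G\not\subset W$, some $g\in\bar G$ has linear part of order $4$. This linear part permutes the two nonzero $2$-torsion classes other than $\eta$, whose sum is $\eta$. So $\bar G$ contains no nontrivial translation. Thus $\bar G=\langle g\rangle$ and $g^2=(-u,v)$. As $g$ commutes with $\iota_1$ and preserves $C$, it has the form $(\pm iu,b/v)$. The commutator of its lift with $(u,-v,w)$ is $\sigma$. So again $\chi$ is the commutator with an element of $W$.

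In both cases the two actions are conjugate by an automorphism preserving each conic bundle. So $c'=c''$, a contradiction.

Thus $\iota_2'\notin\bar G$, and likewise $\iota_2''\notin\bar G$. The classes $c'$ and $c''$ are then determined by the $G$-curve $C$ with the involutions $\iota_2'$ and $\iota_2''$. So these involutions are distinct, and $R=\{\kappa,\iota_1,\iota_2',\iota_2''\}$ with $\kappa\in\bar G$. The group $\bar G$ centralizes $W$, so it lies in $W$. It contains only one reflection, so $\bar G=\langle\kappa\rangle$ and $G\simeq\ZZ_4$. On the double cover of $C/\iota_2'\times C/\iota_2''$ branched along $C$, the preimage of $\langle\kappa\rangle$ is also $\ZZ_4$. By Theorem \ref{thJ} this surface links $c'$ to $c''$. No element of $R$ is left for a further class.
\end{proof}

\subsection{Case $r\le3$.}
Write $\sim$ for the equivalence relation generated by adjacency.

\begin{lemma}\label{r3}
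If $J$-classes $c_1,c_2$ with $r\le3$ are conjugate in $\Cr$, then $c_1\sim c_2$.
\end{lemma}

\begin{proof}
Call a class \emph{linear} if it is defined by the lines through the origin in a faithful two-dimensional representation.

\emph{Step 1.} Suppose that $c_1,c_2$ are linear, with representations $V_1,V_2$.

Let $G$ be abelian. By the theorem of Reichstein and Youssin \cite[Theorem 7.1 and its proof]{RY}, equivariantly birational diagonal representations are related by a monomial map. So both pencils are given by primitive characters of one torus, on which $G$ acts by translations. Two characters which form a basis give the rulings of a $G$-quadric. The Euclidean algorithm now gives $c_1\sim c_2$.

Let $G$ be nonabelian. Then $F$ is the centre of $G$ for both classes. If $F=1$, Theorem \ref{thJ} shows that $c_1,c_2$ are defined by the rulings of $\PP(V_1)\times\PP(V_2)$.

For $F\ne1$ we argue as in \cite{CTZ1}. The blow-up of $\PP(V_i\oplus\CC)$ at the origin has no $G$-fixed point. On it, $F$ fixes exactly two curves pointwise. Both are $G$-isomorphic to $\PP(V_i)$, and their normal characters are $\chi_i^{\pm1}$, where $\chi_i$ is the central character of $V_i$. An equivariant birational map between surfaces without fixed points contracts no invariant irreducible curve. Hence $\PP(V_1)\simeq\PP(V_2)$ and $\chi_1=\chi_2^{\pm1}$. Theorem \ref{thJ} gives $c_1=c_2$.

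\emph{Step 2.} Links of kind (b) on a quadric join adjacent classes. So we may assume that $c_1,c_2$ are the ends of a chain
$$S_1\to X_1\dashrightarrow\dots\dashrightarrow X_n\leftarrow S_2,\qquad X_i\in\mathbb D.$$
Each of $X_1,X_n$ is a plane or a quadric, and $c_1,c_2$ are defined by pencils of lines or conics on them.

If $G$ fixes a point of $X_1$, then $c_1$ is adjacent to a linear class. For a plane this is clear. On a quadric, $G$ acts by affine maps on the complement of the two lines through the fixed point. So this action is linear, and the lines through its origin are plane sections. By Step 1 and symmetry, we may assume that $X_1$ has no fixed point.

Let $X_1$ be a plane. Then $G$ is a transitive subgroup of the group $S_4$ permuting four points. The $2$-subgroups of $S_4$ fix a point of the plane, so $G$ is $A_4$ or $S_4$. These groups have no faithful two-dimensional representation and no normal abelian subgroup of index dividing $4$. So $S_2$ is neither the blow-up of a point of a plane nor that of two points of a quadric. Hence it is also the blow-up of four points of a plane. All embeddings of $G$ in $S_4$ are conjugate, so $c_1=c_2$.

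\emph{Step 3.} Let $X_1$ be a quadric, and let $S_1$ be the blow-up of $(0,0)$ and $(\infty,\infty)$. Then $G\subset T\rtimes\ZZ_2^2$, where $T$ is the torus and $\ZZ_2^2$ is generated by $(y,x)$ and $(1/x,1/y)$. The group $G$ exchanges the rulings, exchanges the two points, and does not fix $(0,\infty)$. So it maps onto $\ZZ_2^2$.

If all links in the chain have $d=4,6,7$, then $X_n\simeq X_1$, and $c_1,c_2$ are adjacent. Otherwise $X_1$ admits a link with $d=5$ or $d=3$. If $d=5$, then $G$ is a subgroup of $S_5$ of order divisible by $5$. Such a group has no quotient $\ZZ_2^2$. So $d=3$. Then $G$ embeds in the symmetry group of the hexagon of lines on a sextic del Pezzo surface. Hence $G\simeq\ZZ_2\times S_3$ and $|G\cap T|=3$. This is Iskovskikh's example \cite{Is2}.

The central involution $z$ commutes with $G\cap T$, so it exchanges the rulings. After possibly replacing $y$ by $1/y$, we have $z=(a/y,a/x)$. Consider the pencil $x/y$, whose class is adjacent to $c_1$. It has $F=\langle z\rangle$, and its $H$-curve is the rational curve $xy=a$. The group $H=S_3\times\ZZ_2$ has only one faithful action on $\PP^1$ up to isomorphism. So this class $c_0$ depends only on $G$.

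Since $G\not\subset S_4$, the surface $X_n$ has a fixed point or is a quadric. If it had a fixed point, the action would be birationally linear. By Step 1, $z$ would then fix two invariant curves on $X_1$, whereas it fixes only one. So $X_n$ is a quadric without fixed points. The same computation gives $c_2\sim c_0\sim c_1$.
\end{proof}

\subsection{Consequences.}
A component of dimension at least $2$ in Theorem \ref{thM} has $m|B|\ge5$. So no point of such a component is conjugate in $\Cr$ to any other point of the parameter space.

We can also decide whether the fixed curves determine the conjugacy class; compare \cite[Section 9]{DI}.

\begin{corollary}
Two embeddings $G\to J$ with $F\simeq\ZZ_2$, whose fixed curves have genus at least $2$, are conjugate in $\Cr$ if and only if these curves are $G$-equivariantly isomorphic.

In contrast, there are two embeddings of $\ZZ_2^2$ with nonconjugate images, both trivial on the base, for which the fixed curves of corresponding involutions are equivariantly isomorphic. All three genera can be arbitrarily large.
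\end{corollary}

\begin{proof}
In the first case $\Pi$ acts by the hyperelliptic involution, and $r\ge6$. Apply Theorems \ref{thJ} and \ref{thC}.

For the second assertion, take a general set $P\subset\CC$ of even cardinality at least $6$. Its stabilizer in $\Gamma$ is trivial. Prescribe the points with the three nontrivial inertia elements to be
$$\big(P,\ (P+1)\cup(P+2),\ \varnothing\big)\quad\text{or}\quad\big(P+2,\ P\cup(P+1),\ \varnothing\big).$$
Both covers exist by Theorem \ref{thM}. Each fixed curve is branched over the union of two of the three sets, and the corresponding unions are translates of each other. The group acts on these curves through their hyperelliptic involutions, so they are equivariantly isomorphic.

The three sets have different cardinalities. By Theorem \ref{thC}, a conjugacy of the subgroups would give an element of $\Gamma$ carrying the first ordered triple to the second. It would have to be $t\mapsto t+2$, which fails on the second set.
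\end{proof}

\section{The list of finite nonsolvable subgroups.}\label{sL}

The orbits of $A_5$ on $\PP^1$ have lengths $12$, $20$, $30$ and $60$. Let $\Phi(t_0,t_1)$ be the form of degree $30$ vanishing on the unique orbit of length $30$. Identify the complement of its image in $\PP^1/A_5$ with $\mathbb A^1$. For a finite set $\Delta\subset\mathbb A^1$, possibly empty, let $\Psi_\Delta$ be the squarefree form whose zero set is the preimage of $\Delta$. Its degree is divisible by $4$. All these forms are $\bar A_5$-invariant, since $\bar A_5$ is perfect.

An equation below denotes the quotient by $\CC^*$ of a hypersurface in $\CC^2_{x,y}\times(\CC^2_{t_0,t_1}\setminus0)$. The variables $t_0,t_1$ have weight $1$. The variables $x,y$ have the integer weights which make the equation homogeneous; in rows 3 and 4 these weights are equal. The group $\bar A_5$ acts on $t_0,t_1$ only. A dihedral group $D_l$ acts by $(\varepsilon_lx,\varepsilon_l^{-1}y)$ and $(y,x)$, and $\ZZ_2^2$ acts by $(\pm x,\pm y)$.

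\begin{theorem}\label{thL}
Every finite nonsolvable subgroup of $\Cr$ is conjugate to exactly one group among the eleven groups of Theorem \ref{eleven} and the groups in the following table.
{\small
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l|l}
&\text{Group}&\text{Surface}&\text{Parameters}\\ \hline
1&P\times A_5&\PP^1\times\PP^1,\ \text{product action}&\text{none}\\
2&\ZZ_{2n}\circ\bar A_5,\ n\ge2&\CC^2,\ \text{linear action}&\text{none}\\
3&D_n\times A_5,\ n=1\text{ or }n\ge3&xy=\Psi_\Delta&\Delta\\
4&D_{2n}\circ\bar A_5,\ n\ge2&xy=\Phi\Psi_\Delta&\Delta\\
5&\bar A_5&y^2=\Phi\,(x^2-\Psi_\Delta)&\Delta\\
6&\ZZ_2^2\times A_5&\Psi_{\Delta_0}+\Psi_{\Delta_1}x^2+\Psi_{\Delta_2}y^2=0&\{\Delta_0,\Delta_1,\Delta_2\}\\
7&\ZZ_2^2\circ\bar A_5\simeq\ZZ_2\times\bar A_5&\Phi\Psi_{\Delta_0}+\Psi_{\Delta_1}x^2+\Psi_{\Delta_2}y^2=0&\Delta_0,\{\Delta_1,\Delta_2\}
\end{array}
$$}
Here $P$ is $1$, $\ZZ_n$ with $n\ge3$, $A_4$, $S_4$ or $A_5$. The set $\Delta$ is any finite subset of $\mathbb A^1$, and $\Delta_0,\Delta_1,\Delta_2$ are any pairwise disjoint finite subsets. Braces denote unordered collections.
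\end{theorem}

\begin{proof}
Let $G\subset J$ be nonsolvable. If $B$ is solvable, then $F\simeq A_5$. This group is self-normalizing in $\Gamma$, so $G\simeq A_5\times B$. By Theorem \ref{thJ} the action is conjugate to a product action, and we may exchange the factors. So we assume that $B$ is the fixed subgroup $A_5\subset\Gamma$.

The outer automorphism group of $F$ is solvable. So $G$ is generated by $F$ and the centralizer of $F$. This centralizer is a central extension of $A_5$, and its derived subgroup is $A_5$ or $\bar A_5$. Hence $G$ is $F\times A_5$ or $F\circ\bar A_5$, compatibly with the map to $B$. These are exactly the groups in the table. They are pairwise nonisomorphic, as one sees from the solvable radical and the last term of the derived series. Each acts on the indicated surface, because $-1\in\bar A_5$ changes the signs of the fibre variables of odd weight.

In rows 1 and 2 we have $\Pi=1$, so Theorem \ref{thJ} gives a single class.

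In the other rows $B$ acts trivially on $\Pi$. So two $H$-curves over $\PP^1$ differ by a homomorphism $\xi:\Gal(\bar k/k)\to\Pi$, where $k=\CC(\PP^1/A_5)$. The ramification indices of $\PP^1\to\PP^1/A_5$ over $\mathbb A^1$ are odd. Hence, over a point $s\in\mathbb A^1$, the inertia elements of the two curves differ by the inertia element of $\xi$ at $s$. Since $\mathbb A^1$ is simply connected, an $H$-curve is determined by its inertia function $\mathbb A^1\to\Pi$.

We compute this function for the listed surfaces by Remark \ref{fixed}. In rows 3, 4 and 5 the $H$-curve is $x^2=\Psi_\Delta$, $x^2=\Phi\Psi_\Delta$ and $x^2=\Psi_\Delta$ respectively. So the function has support $\Delta$. In rows 6 and 7 it takes the values $(-x,-y)$, $(-x,y)$, $(x,-y)$ on $\Delta_0,\Delta_1,\Delta_2$, and is trivial elsewhere. Thus every finitely supported function occurs, and the table is complete.

Suppose that two groups of the table are conjugate. The singular fibres form a union of $A_5$-orbits, so $r=0$ or $r\ge12$. If both groups have $r=0$, all the parameter sets are empty, and the entries coincide. Otherwise the groups are conjugate in $J$ by Theorem \ref{thC}. The conjugating map acts on the base by an element of the normalizer of $A_5$, which is $A_5$ itself. So the inertia functions agree up to an automorphism of $\Pi$. In row 7 this automorphism fixes $(-x,-y)$, which generates the centre of the derived subgroup. Conversely, the permitted permutations of the $\Delta_i$ are realized by permuting the homogeneous coordinates of the conic.
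\end{proof}

\begin{remark}
The list in \cite[Section 5]{Ts} contains $D_{2n}\times\bar A_5$ for $n\ge1$ and $\ZZ_{2n}\times\bar A_5$ for $n\ge2$. These groups do not embed in $\Cr$; the central products above take their place. The action of $S_5$ on the quadric should also be added to \cite[Theorem 2.2]{Ts}.
\end{remark}

\end{document}
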